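# Least Degrees of Plane Curves with Multiple Points in Any Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract:** We improve Nagata's inequality $d>m\sqrt n$, for plane curves of degree $d$ with $n$ general points of multiplicity $m$, by an additive term of about $\sqrt n/2$ when $m$ is large. The bound holds in every characteristic. For $m\ge 3\sqrt n/2$, the least such degree is either the conjectured value or one less.

## 1. Introduction

The ground field $\mathbf k$ is algebraically closed, of any characteristic. Let $d(m,n)$ be the smallest degree of a plane curve having multiplicity at least $m$ at each of $n$ general points. A count of conditions gives $d(m,n)\le e(m,n)$, where $e(m,n)$ is the least $d\ge0$ with $(d+1)(d+2)>nm(m+1)$. Equality is conjectured for $n\ge10$ ([H1], [Hi]). We put
$$\mu=\mu(m,n)=(m+\tfrac12)\sqrt n-\tfrac32 .$$
Since $(d+1)(d+2)=(d+\frac32)^2-\frac14$, we have $e(m,n)\le\lfloor\mu\rfloor+1$.

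Harbourne [H2] proved $d(m,n)\ge\lceil m\lambda_n\rceil$, where $\lambda_n=n\lfloor\sqrt n\rfloor/\lceil\sqrt n\lfloor\sqrt n\rfloor\rceil\le\sqrt n$. This has been superseded by the proof of Nagata's conjecture [N] that $d(m,n)>m\sqrt n$ for $n\ge10$. The proof is due to OpenAI [O] over $\mathbf C$ and was extended to all characteristics by Ito [I]; see also [T], [Br] and [M].

Nagata's bound still falls short of $\mu$ by $(\sqrt n-3)/2$. In characteristic zero, $d(m,n)=e(m,n)$ is known when $n$ is a square ([CM], [E], [R]), when $m\le42$ [D], and when $n\ge4m^2$ [R]. In any characteristic it holds once $n$ is large enough in terms of $m$ [AH]. None of these results treats a fixed nonsquare $n$ with $m$ large.

We show (Theorem 3.2) that, over any $\mathbf k$,
$$d(m,n)>m\sqrt n+\frac{s-3}2-\frac{\sqrt n-s}4
\qquad\text{for every integer $s$ with } 3\le s\le\frac{4m-1}{4m+1}\sqrt n .$$
The same argument bounds from above the degree in which the points impose independent conditions. In Sections 4 and 5 we deduce that:

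- the bound exceeds $m\sqrt n$ for all $m$ when $n\ge127$, and for all large $m$ when $n\ge17$;
- if $n\ge12$ and $m\ge3\sqrt n/2$, then $d(m,n)$ is $e(m,n)$ or $e(m,n)-1$, and the Hilbert function is the expected one in all but at most two degrees;
- for each nonsquare $n\ge10$, we have $d(m,n)=e(m,n)$ for a set of $m$ of density at least $1-\frac34(\sqrt n-\lfloor\sqrt n\rfloor)$.

We do not prove the full conjecture; Remark 5.3 describes what is missing.

The strategy is that of [O], as presented in [T] and [M]. There one filters forms by powers of a degenerating cubic and obtains the monomials of a sheared triangle. Bruce [Br] bounds the exponents by a tropical argument on a cycle, and [Br] and [I] also use nodal curves of higher degree, in order to compute Seshadri constants. The new step here is Proposition 3.1, which finds the limiting monomials exactly, in each degree, for a suitable curve of any degree $s\ge3$. The term $(s-3)/2$ is $(g-1)/s$, where $g$ is the genus of that curve.

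## 2. Background

Fix $s\ge3$. Let $h(\delta)$ be the dimension of the space of ternary forms of degree $\delta$ modulo a form of degree $s$, and write $c_+=\max(c,0)$. Then $h(0)=1$. Raising $s$ one step at a time gives
$$h(\delta)=3\delta+\sum_{i=4}^s(\delta-i+2)_+\qquad(\delta\ge1).\tag{1}$$
Define an increasing function $f$ on $[-\frac12,\infty)$ by $f(w)=\frac12(w+\frac12)^2$ for $w\le\frac12$ and $f(w)=w$ for $w\ge\frac12$.

**Lemma 2.1:** *If $\delta\ge0$ and $\delta=sw+(s-3)/2$, then $s^2w\le h(\delta)\le s^2f(w)$.*

**Proof:** We have $s^2w=3\delta+\sum_{i=4}^s(\delta-i+2)$. This gives the first inequality, with equality for $\delta\ge s-2$. If $\delta\ge s-1$, then $w>\frac12$ and we are done. If $\delta\le s-2$, then $w<\frac12$ and
$$h(\delta)=\tbinom{\delta+2}2<\tfrac12(\delta+\tfrac32)^2=s^2f(w).\qquad\diamondsuit$$

For a finite set $S\subset\mathbf Z\times\mathbf Z_{\ge0}$, let $V(S)$ be the span of the monomials $x^ay^j$ with $(a,j)\in S$. We call $S_a=\{j:(a,j)\in S\}$ a *column* of $S$, and we put $A_b=\{a:|S_a|>b\}$. Part (a) of the next lemma is the argument of [M, Proposition 2.4], which follows [O] and [T]. Part (b) is its dual.

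**Lemma 2.2:** *Suppose each column of $S$ consists of consecutive integers. Let $x_1,\dots,x_n\in\mathbf k^*$ be distinct, and let $Z$ be the union of the points $(x_i,1)$, each taken with multiplicity $m$.*

*(a) If $A_m=\emptyset$, and $A_b$ is contained in a set of $n(m-b)$ consecutive integers for each $0\le b<m$, then $V(S)\to\mathcal O_Z$ is injective.*

*(b) If $A_b$ contains $n(m-b)$ consecutive integers for each $0\le b<m$, then $V(S)\to\mathcal O_Z$ is surjective.*

**Proof:** Let $P=\prod(x-x_i)$. A Laurent polynomial $\sum g_b(x)(y-1)^b$ vanishes on $Z$ exactly when $P^{m-b}$ divides $g_b$ for all $b<m$.

(a) Write a nonzero element of $V(S)$ as $\sum x^aq_a(y)$. Each nonzero $q_a$ is a power of $y$ times a polynomial of degree less than $|S_a|$. Its order at $y=1$ is therefore less than $|S_a|$. Let $b$ be the least of these orders, so $b<m$. Then $g_b$ is nonzero and its exponents lie in $A_b$. Thus $g_b$ is a power of $x$ times a polynomial of degree less than $n(m-b)$, and $P^{m-b}$ does not divide it.

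(b) For $a\in A_b$, the space $V(S)$ contains $x^ay^j(y-1)^b$ for some $j$. The filtration of $\mathcal O_Z$ by powers of $y-1$ has quotients $\mathbf k[x]/(P^{m-b})$. The $b$th quotient is spanned by any $n(m-b)$ consecutive powers of the unit $x$. $\diamondsuit$

We also need the standard passage from sections on a degenerating curve to functions on its dual graph (compare [Ba]). We spell it out in the case we use.

Let $R=\mathbf k[[t]]$ and $K=\mathbf k((t))$. Take lines $\ell_1,\dots,\ell_s$, no three concurrent, and positive integers $L_{ij}=L_{ji}$. There is a form $G$ of degree $s$ over $R$, reducing to $\ell_1\cdots\ell_s$, which in suitable formal coordinates at each node $\ell_i\cap\ell_j$ equals
$$uv-t^{L_{ij}}.$$
Indeed, in the universal family of forms of degree $s$, the equation at a node takes the shape $uv-q_{ij}$, in any characteristic. The linear term of $q_{ij}$ is, up to a nonzero scalar, evaluation at the node. The nodes impose independent conditions on forms of degree $s$, since $\prod_{r\ne i,j}\ell_r$ vanishes at all of them but one. So the $q_{ij}$ are part of a system of formal coordinates, and we may set $q_{ij}=t^{L_{ij}}$. The curve $G=0$ over $K$ is smooth, hence integral.

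Let $\Gamma$ be the complete graph on the vertices $1,\dots,s$, with the edge $ij$ of length $L_{ij}$. Let $g$ be a form of degree $\delta$ over $K$ that is not divisible by $G$. At the node $\ell_i\cap\ell_j$, let $u$ be the coordinate along $\ell_i$. Substituting $v=t^{L_{ij}}/u$ expands $g$ as $\sum_{a\in\mathbf Z}c_au^a$. At the point of the edge $ij$ at distance $r$ from $i$, put
$$\psi(r)=\min_a\,(\operatorname{val}c_a+ar).$$
The value at the vertex $i$ is the $t$-adic order of $g$ along $\ell_i$. So we obtain a continuous, piecewise linear function $\psi$ on $\Gamma$.

**Lemma 2.3:** *The function $\psi$ has integer slopes and is concave on each edge. At each vertex the outgoing slopes sum to at most $\delta$. All slopes have absolute value at most $s\delta$.*

**Proof:** The first statement follows from the definition.

The restriction of $t^{-\psi(i)}g$ to $\ell_i$ is a nonzero rational section of $\mathcal O(\delta)$ with no poles away from the nodes. Its order at a node is the outgoing slope of $\psi$ along the corresponding edge. This gives the second statement.

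For the third, take a generic real number $c$. The slopes with which $\psi$ leaves the set $\{\psi\le c\}$ are positive. Their sum equals the total, over all vertices and break points in this set, of the outgoing slopes. By the first two statements that total is at most $s\delta$. Every nonzero slope occurs in this way, up to sign, for some $c$. $\diamondsuit$

## 3. The Main Result

We first replace the forms of degree $d$ by a space of monomials in which every row is an unbroken interval.

**Proposition 3.1:** *Let $s\ge3$ and $d\ge0$ be integers and let $\xi$ be real. For $0\le j\le d/s$ put $\delta_j=d-sj$, and let*
$$S=\{(a,j)\in\mathbf Z^2:\ 0\le j\le d/s,\quad \xi\delta_j\le a<\xi\delta_j+h(\delta_j)\}.$$
*Then $|S|=\binom{d+2}2$. Moreover, $n$ general points of multiplicity $m$ impose at least as many conditions on forms of degree $d$ as any $n$ distinct points of $(\mathbf k^*)^2$ of multiplicity $m$ impose on $V(S)$.*

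**Proof:** We have $|S|=\sum h(\delta_j)=\binom{d+2}2$. Adding $1$ to $\xi$ changes $V(S)$ by an automorphism of the torus and a monomial factor. So we may assume $-1\le\xi<0$.

*The graph.* We choose rational edge lengths. They can be rescaled to integers afterwards, which does not affect slopes.

The triangle with vertices $1,2,3$ will be a circle of length $1$. Mark on it a point $z$ inside an edge, and orient the circle so that $\operatorname{val}u$ increases along that edge. Let $\theta_i\in(0,1)$ be the distance from vertex $i$ forward to $z$. Choose the $\theta_i$ distinct and rational, with $\theta_1$ very small and $\theta_2+\theta_3+\xi$ very small and positive. Both are to be small in terms of $d$, $s$ and $\xi$.

Choose $L_{14},\dots,L_{1s}$ in turn so that
$$L_{1i}>sd\,\bigl(1+L_{14}+\dots+L_{1,i-1}\bigr).$$
Give every remaining edge a length greater than $sd\,(1+L_{14}+\dots+L_{1s})$, and call these edges *long*. Let $G$ be a form as in Section 2 for these lengths.

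*The slopes.* Let $g$ have degree $\delta\le d$ and not be divisible by $G$, and let $\psi$ be its function on $\Gamma$. Any two vertices are joined by a path of edges that are not long. By Lemma 2.3, the values of $\psi$ at the ends of a long edge therefore differ by less than the length of that edge. By concavity and integrality, the outgoing slope at either end of a long edge is at least $0$. It is at least $1$ if $\psi$ is larger at the other end.

Let $i\ge4$, and let $-p$ be the outgoing slope at vertex $1$ along the edge $1i$. Suppose $p\ge1$. By concavity, $\psi(i)\le\psi(1)-L_{1i}$. The choice of $L_{1i}$ then gives $\psi(i)<\psi(i')$ for all $i'<i$. So at vertex $i$ the outgoing slope is

- at least $p$ toward vertex $1$,
- at least $1$ toward each of $2,\dots,i-1$,
- at least $0$ toward all other vertices.

Hence $p+(i-2)\le\delta$. In every case, therefore, $p\le(\delta-i+2)_+$.

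It follows that, as we travel around the circle, the slope of $\psi$ rises by at most $N_i$ at vertex $i$, where
$$N_1=\delta+\sum_{i=4}^s(\delta-i+2)_+,\qquad N_2=N_3=\delta .$$
Elsewhere on the circle the slope does not rise.

*The exponents.* Let $z$ lie at distance $r$ along its edge, which has length $L$. Substitute $u=t^rx$ and $v=t^{L-r}x^{-1}$. Then $g$ becomes an element of $\mathbf k[x,x^{-1}]((t))$. Suppose $x^a$ occurs in its leading coefficient. Then $a$ attains the minimum defining $\psi(z)$, so the slope of $\psi$ is at most $a$ just after $z$ and at least $a$ just before $z$. The slope has integral zero around the circle. Integrating forward from $z$, and then backward from $z$, gives
$$-\sum N_i\theta_i\ \le\ a\ \le\ \sum N_i-\sum N_i\theta_i .$$
For $\delta=0$ this says $a=0$. For $\delta\ge1$ we have $\sum N_i=h(\delta)$ by (1), and $-\sum N_i\theta_i=\xi\delta-\eta$ with $\eta>0$ as small as we please. In both cases
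$$\xi\delta\le a<\xi\delta+h(\delta).$$

There are exactly $h(\delta)$ such integers $a$. The forms of degree $\delta$ modulo $G$ embed in $\mathbf k[x,x^{-1}]((t))$ as a $K$-subspace of dimension $h(\delta)$. Since $R$ is complete, this subspace has a basis whose leading coefficients are linearly independent over $\mathbf k$. So for each $a$ in the above range there is a form $g_{\delta,a}$ of degree $\delta$ with leading coefficient $x^a$, and these forms give a basis modulo $G$.

*The points.* The forms $G^jg_{\delta_j,a}$, for $(a,j)\in S$, are a basis of the forms of degree $d$ over $K$. Now substitute
$$u=t^rx,\qquad v=t^{L-r}x^{-1}(1+t^Ny),$$
with $N$ large. This sends $G$ to $t^{L+N}y$ and does not change the leading coefficients of the $g_{\delta_j,a}$. After scaling by powers of $t$, our basis therefore maps into $\mathbf k[x,x^{-1},y][[t]]$ and reduces modulo $t$ to the monomial basis of $V(S)$.

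Under the same substitution, distinct points $(x_i,y_i)\in(\mathbf k^*)^2$ define distinct $K$-points $P_i$ of the plane. If a form has multiplicity at least $m$ at $P_i$, then its image has no Taylor terms of order less than $m$ at $(x_i,y_i)$. The matrix of these Taylor coefficients on our basis has entries in $R$, and it reduces to the corresponding matrix for $V(S)$. Its rank is at least the rank of its reduction. So the $P_i$ impose at least as many conditions on forms of degree $d$ as the $(x_i,y_i)$ impose on $V(S)$. By semicontinuity, the same is true of general points. $\diamondsuit$

When $\xi\ge0$, both endpoints of row $j$ of $S$ are nonincreasing in $j$. The columns of $S$ then consist of consecutive integers, so Lemma 2.2 applies. It remains to choose $\xi$.

**Theorem 3.2:** *Let $m,n,s$ be positive integers with $s\ge3$, and put $\varepsilon=\sqrt n-s$.*

*(a) If $(4m-1)\varepsilon\ge2s$, then*
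$$d(m,n)>\mu-\tfrac34\varepsilon=m\sqrt n+\frac{s-3}2-\frac\varepsilon4 .$$

*(b) If $\varepsilon\ge0$ and $d\ge\mu+\frac12\varepsilon$, then $n$ general points of multiplicity $m$ impose independent conditions on forms of degree $d$.*

**Proof:** (a) Let $0\le d\le\mu-\frac34\varepsilon$. We must show that no nonzero form of degree $d$ has the given multiplicities. Put
$$T=\frac{m\sqrt n-\varepsilon/4}{s},\qquad \tau=\frac{s^2T}m,\qquad \sigma=\tau-s^2,\qquad w_j=T-j .$$
The hypothesis on $\varepsilon$ says that $T\ge m+\frac12$. Hence $\sigma/s^2\ge1/(2m)$. The hypothesis on $d$ says that $\delta_j\le sw_j+(s-3)/2$. Hence, whenever $\delta_j\ge0$, we have $w_j>-\frac12$, and $h(\delta_j)\le s^2f(w_j)$ by Lemma 2.1.

Take $S$ as in Proposition 3.1 with $\xi=\sigma/s$. Use the shifted coordinate $\alpha=a-\sigma(d/s-T)$. Then row $j$ of $S$ lies in the range
$$\sigma w_j\le\alpha<\sigma w_j+s^2f(w_j).$$

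Let $0\le b\le m$ and $a\in A_b$. The column $S_a$ contains $j$ and $j+b$ for some $j\ge0$. With $w=w_{j+b}\le T-b$, this gives
$$\sigma(w+b)\le\alpha<\sigma w+s^2f(w).\tag2$$
Since $T-b\ge\frac12$ and $f$ is increasing, the right inequality gives
$$\alpha<\tau(T-b).\tag3$$

For a lower bound on $\alpha$, put $\gamma=\sigma b/s^2$, so that $2\gamma\ge b/m$. By (2) we have $f(w)>\gamma$. If $\gamma\ge\frac12$, then $w>\gamma$. If $\gamma<\frac12$, then $w>\sqrt{2\gamma}-\frac12$, and so
$$\gamma-w<\tfrac12\bigl(1-\sqrt{2\gamma}\bigr)^2\le\tfrac12(1-2\gamma)\le\tfrac12(1-b/m).$$
In both cases $w>\gamma-\frac12(1-b/m)$. The left inequality of (2) now gives
$$\alpha>\frac{\sigma\tau}{s^2}\,b-\frac{\sigma}{2m}(m-b).\tag4$$

We have $\tau+\sigma\tau/s^2=\tau^2/s^2$ and $\tau T=m\tau^2/s^2$. So (3) and (4) confine $A_b$ to an open interval of length
$$\Bigl(\frac{\tau^2}{s^2}+\frac\sigma{2m}\Bigr)(m-b).$$
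Here $\tau/s=\sqrt n-\varepsilon/(4m)$ and $\sigma\le s\varepsilon=\varepsilon\sqrt n-\varepsilon^2$. Therefore
$$\frac{\tau^2}{s^2}+\frac\sigma{2m}\le n+\frac{\varepsilon^2}{16m^2}-\frac{\varepsilon^2}{2m}\le n .$$
Thus $A_m$ is empty, and for $b<m$ the set $A_b$ lies within $n(m-b)$ consecutive integers. Lemma 2.2(a) and Proposition 3.1 show that general points impose $\binom{d+2}2$ conditions, as required.

(b) This time put
$$T=\frac{d-(s-3)/2}s,\qquad\tau=s\sqrt n,\qquad\sigma=\tau-s^2\ge0 .$$
Define $w_j$, $\xi$ and $\alpha$ from these as before. The hypothesis on $d$ says that $\tau(T+1)\ge n(m+1)$. By Lemma 2.1, row $j$ of $S$ contains every lattice point with $\sigma w_j\le\alpha<\tau w_j$.

Let $0\le b<m$, and suppose that the integer $a$ satisfies
$$\frac{\sigma\tau}{s^2}(b+1)\le\alpha<\tau(T-b).\tag5$$
Let $w$ be the least element of $T+\mathbf Z$ with $\tau w>\alpha$. Then $0<w\le T-b$, so $w,w+1,\dots,w+b$ are all among the $w_j$. Also $w\le\alpha/\tau+1$, so by (5)
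$$\sigma(w+b)\le\frac{\sigma\alpha}\tau+\sigma(b+1)\le\frac{\sigma\alpha}\tau+\frac{s^2\alpha}\tau=\alpha .$$
Hence the $b+1$ corresponding rows all meet column $a$; that is, $a\in A_b$.

Since $\sigma\tau/s^2=n-\tau$, the half-open interval (5) has length $\tau(T+1)-n(b+1)\ge n(m-b)$. Now apply Lemma 2.2(b) and Proposition 3.1. $\diamondsuit$

## 4. Comparisons

The best choice in Theorem 3.2(a) is the largest admissible $s$, namely
$$s(m,n)=\Bigl\lfloor\frac{4m-1}{4m+1}\sqrt n\Bigr\rfloor .$$
When $s=s(m,n)\ge3$, write $B(m,n)$ for the resulting bound:
$$d(m,n)>B(m,n)=m\sqrt n+\frac{3s-\sqrt n-6}4 .$$
Since $\lambda_n\le\sqrt n$, a comparison with Nagata's bound is also a comparison with the bound of [H2].

**Proposition 4.1:** *Assume $s(m,n)\ge3$.*

*(a) If $n\ge127$, then $B(m,n)>m\sqrt n$ for all $m\ge1$.*

*(b) If $n\ge17$, then $B(m,n)-m\sqrt n$ is a positive constant for all large $m$. This constant is at least $\frac12\sqrt n-\frac94$.*

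*(c) We have $0\le e(m,n)-d(m,n)<\dfrac74+\dfrac{3\sqrt n}{8m+2}$.*

**Proof:** (a) We have $s>\frac35\sqrt n-1$. So $3s-\sqrt n-6>\frac45\sqrt n-9$, which is positive for $n\ge127$.

(b) For large $m$ we have $s=\lceil\sqrt n\rceil-1\ge\sqrt n-1$, which gives the estimate. The estimate is positive for $n\ge21$. For $17\le n\le20$ we have $s=4$, and the constant is $(6-\sqrt n)/4>0$.

(c) We have $e(m,n)\le\mu+1$ and $d(m,n)>\mu-\frac34\varepsilon$, where $\varepsilon<1+2\sqrt n/(4m+1)$. $\diamondsuit$

For example, take $n=101$ and $m=200$. The bound of [H2] gives $d(m,n)\ge2000$, and Nagata's inequality gives $d(m,n)\ge2010$. Theorem 3.2(a) with $s=10$ gives $d(m,n)\ge2014$. This is $e(200,101)$, so it is the exact value.

In characteristic zero, Nagata's inequality together with Kawamata–Viehweg vanishing gives independence of conditions for $d>(m+1)\sqrt n-3$. With $s=\lfloor\sqrt n\rfloor$, Theorem 3.2(b) lowers this threshold by $(s-3)/2$, and it uses no vanishing theorem.

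## 5. The Conjectured Value

We say that the Hilbert function is *as expected* in degree $d$ if $n$ general points of multiplicity $m$ impose $\min\bigl(\binom{d+2}2,\,n\binom{m+1}2\bigr)$ conditions on forms of degree $d$.

**Theorem 5.1:** *Let $n\ge12$ and $m\ge3\sqrt n/2$. Then*
$$e(m,n)-1\le d(m,n)\le e(m,n).$$
*Moreover, the Hilbert function is as expected in every degree $d$ outside the interval $\mu-1<d<\mu+\frac12$.*

**Proof:** Here $2\sqrt n/(4m+1)<\frac13$. So $s=s(m,n)$ satisfies $s\ge3$ and $\sqrt n-s<\frac43$. Theorem 3.2(a) gives $d(m,n)>\mu-1$. Since $e(m,n)\le\mu+1$, the first assertion follows, as does the second for $d\le\mu-1$. For $d\ge\mu+\frac12$, apply Theorem 3.2(b) with $s=\lfloor\sqrt n\rfloor$. $\diamondsuit$

**Theorem 5.2:** *Let $n\ge10$ be a nonsquare, and put $\varepsilon=\sqrt n-\lfloor\sqrt n\rfloor$. Suppose that $(4m-1)\varepsilon\ge2\lfloor\sqrt n\rfloor$ and $\mu-\lfloor\mu\rfloor\ge\frac34\varepsilon$. Then*
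$$d(m,n)=e(m,n)=\lfloor\mu\rfloor+1 .$$
*For fixed $n$, these hypotheses hold for a set of $m$ of density $1-\frac34\varepsilon>\frac14$.*

**Proof:** Theorem 3.2(a) with $s=\lfloor\sqrt n\rfloor$ gives $d(m,n)>\mu-\frac34\varepsilon\ge\lfloor\mu\rfloor$. On the other hand $d(m,n)\le e(m,n)\le\lfloor\mu\rfloor+1$. The density statement follows from the equidistribution of $m\sqrt n$ modulo $1$. $\diamondsuit$

For $n=s^2+1$, for instance, the density exceeds $1-3/(8s)$.

**Remark 5.3:** The statement one wants is that $d(m,n)=e(m,n)$ for all $m\ge1$ and $n\ge10$, in every characteristic. We have not proved it. For $m\ge3\sqrt n/2$ one degree can remain undecided, and for smaller $m$ the gap is the one bounded in Proposition 4.1(c). For $10\le n\le16$ our lower bound adds nothing to Nagata's inequality.

The loss of $\frac34\varepsilon$ has two sources. A loss of $\frac12\varepsilon$ comes from replacing each set $A_b$ by an interval containing it. The remaining $\frac14\varepsilon$ pays for the last row of $S$, where $\mathcal O(\delta)$ can be special on the auxiliary curve. $\diamondsuit$
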